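\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\CS}{\mathit{CS}}
\newcommand{\Is}{I^{\#}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Distinguishing exotic $\mathbb{R}^4$'s with the Chern--Simons filtration}
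\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be any slice disk for any nontrivial knot. We show that attaching to the complement of $D$ a Casson handle with an infinite chain of double points of one sign gives an exotic $\R^4$, and that varying the Casson handle gives continuum many diffeomorphism types. These are distinguished by a countable group of real numbers, which we associate to an end using the Chern--Simons filtration on framed instanton homology. As an application, every $4$-manifold with a collared end has continuum many smooth structures. In particular this holds for $Y\times\R$, for every closed $3$-manifold $Y$.
\end{abstract}

\maketitle

\section{Introduction}

Euclidean space has exotic smooth structures only in dimension four. Their existence follows from work of Freedman and Donaldson, and Taubes \cite{Tau87} showed that there are uncountably many. It remains hard to decide which members of a given family are exotic, or how many diffeomorphism types the family contains.

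One of the simplest families consists of the \emph{slice $\R^4$'s}. Given a slice disk $D\subset B^4$ for a knot $K$ and a Casson handle $H$, attach $H$ to $B^4\setminus\nu(D)$ along a $0$-framed meridian, and let $\cR(D,H)$ be the interior of the result. Eli, Hom and Lidman \cite{EHL} proved that $\cR(D,\CH^+)$ is exotic when $K$ is nontrivial, where $\CH^+$ has one positive double point at each stage. By varying $K$ they obtained a countably infinite family. We allow many more Casson handles, and we obtain an uncountable family from each single disk.

\begin{theorem}\label{thm:main}
Let $H$ be a Casson handle with an infinite positive chain or an infinite negative chain, and let $D$ be a slice disk for a nontrivial knot.
\begin{enumerate}
\item\label{it:main1} The manifold $\cR(D,H)$ is an exotic $\R^4$.
\item\label{it:main2} There are Casson handles $H_t$, indexed by the Cantor set and depending only on $H$, such that each $\cR(D,H_t)$ is an exotic $\R^4$ embedded in $\cR(D,H)$, and each diffeomorphism type, with either orientation, occurs for at most countably many $t$.
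\end{enumerate}
\end{theorem}

\noindent Chains are defined in Section \ref{sec:background}. A disk for the unknot only ever produces the standard $\R^4$ (see \cite[\S1.1]{EHL}). So the number of manifolds obtained from a given disk is now known in every case.

\begin{corollary}\label{cor:count}
For every slice disk $D$ of a nontrivial knot, the manifolds $\cR(D,H)$, as $H$ ranges over all Casson handles, represent exactly continuum many diffeomorphism types.
\end{corollary}

The invariant behind Theorem \ref{thm:main} survives end-summing. An end of a topological $4$-manifold is \emph{collared} if it has a closed neighborhood homeomorphic to $Y\times[0,\infty)$ for a closed, connected $3$-manifold $Y$.

\begin{theorem}\label{thm:collared}
Let $V$ be a connected topological $4$-manifold without boundary, not necessarily orientable, with at least one collared end. Then $V$ has exactly continuum many smooth structures up to diffeomorphism.
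\end{theorem}

\begin{corollary}\label{cor:product}
For every closed, connected $3$-manifold $Y$, orientable or not, $Y\times\R$ has continuum many pairwise nondiffeomorphic smooth structures that embed smoothly in the standard one.
\end{corollary}

\subsection{Background and context.}
The closest earlier results are the following.
\begin{enumerate}
\item DeMichelis and Freedman \cite{DF92} obtained uncountably many ribbon $\R^4$'s by varying the Casson handles; see also \cite{BG96}. Their argument applies to special disk complements, which come from nontrivial $h$-cobordisms.
\item Gadgil \cite{Gad10} defined end Floer homology, and used it to show that suitable Stein Casson handles give exotic slice $\R^4$'s. Eli, Hom and Lidman \cite{EHL} graded this invariant and proved the results quoted above. They also proved Theorem \ref{thm:main}\eqref{it:main1} when $K$ is the Whitehead double of a nontrivial slice knot \cite[Theorem 1.3]{EHL}. Further countable families and applications appear in \cite{Eli1,Eli2,EW,Shr}.
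\item Bi\v zaca and Etnyre \cite{BE98} found countably many smoothings of $Y\times\R$ and of manifolds with a collared end (one case was completed by Ganzell; see \cite[\S1]{Gom17}). They observed that shaving the end gives uncountably many unless the end is periodic. Countably many smoothings of $Y\times\R$ are also obtained in \cite[Theorem 1.5]{EHL}.
\item Uncountably many smoothings of a collared end were known when $Y$, or a finite cover of $Y$, embeds suitably in a connected sum of copies of $\CP^2$; see \cite{Fan99} and \cite[Corollary 9.4.25]{GS99}. Whether every open $4$-manifold has uncountably many smoothings is a longstanding question \cite[Question 1.1]{Gom17}.
\end{enumerate}

We do not settle that question for ends that are not collared. We also do not decide whether $\cR(D,H)$ is exotic for every Casson handle $H$; Remark \ref{rem:sharp} shows that the hypothesis on chains is exactly the limit of our rank argument. Finally, our families vary the handle, so they complement the comparison of different knots with the fixed handle $\CH^+$ in \cite{EHL}.

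\subsection{Overview of proof strategy}
Following Gadgil, we exhaust an end by cobordisms and study the induced maps, but we use framed instanton homology $\Is$. The Chern--Simons functional assigns a real \emph{level} to each nonzero class, and cobordism maps do not raise levels, up to a topological shift. The differences of limiting levels generate a countable subgroup of $\R$ that is an invariant of the end.

We then prove two facts about slice $\R^4$'s. First, the map across a Casson tower with a positive chain has rank at least two. Second, in any two-dimensional subspace, some level drops strictly across each further stage. It follows that along a nested family of slice $\R^4$'s a certain combination of levels is strictly decreasing. It therefore takes uncountably many values, while each manifold accounts for only countably many. Levels add under connected sum, so the flat connections on a $3$-manifold $Y$ do not interfere, and this gives Theorem \ref{thm:collared}.

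The nested families, and the use of simple connectivity to force positive energy, go back to \cite{Tau87,DF92}. Numerical invariants from filtered instanton homology were developed in \cite{Dae20,NST,DML}. In particular, correcting the filtration by the grading, and the strict inequality for simply connected cobordisms between homology spheres, appear in \cite{DML}. Our $3$-manifolds have $b_1>0$, and the main new analytic point is to control the trivial connection in that setting (Proposition \ref{prop:strict}). The use of Lefschetz fibrations to prove nonvanishing follows \cite{Pla04,BS18}.

\subsection{Organization.}
Section \ref{sec:background} covers Casson handles, exhaustions and end-sums. Section \ref{sec:prelim} recalls framed instanton homology. Section \ref{sec:levels} defines the invariant of ends and proves the strict inequality. Section \ref{sec:rank} proves the rank bound. Section \ref{sec:collared} constructs the smoothings needed for general collared ends, and Section \ref{sec:proofs} proves the theorems above.

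\section{Noncompact 4-manifold background}\label{sec:background}

\subsection{Casson handles}
We refer to \cite{Cas86,Fre82,GS99} for the construction. A Casson handle is described by a rooted tree with a vertex for each self-plumbed handle and a signed edge for each double point. An \emph{infinite positive} (or \emph{negative}) \emph{chain} is an infinite path from the root all of whose edges have that sign. We use the following facts.

\begin{enumerate}
\item[(C1)] A Casson tower with $k$ double points in its top stage is diffeomorphic to $\natural^k S^1\times B^3$. Attaching $2$-handles to some of its top double point loops prunes the corresponding branches, and attaching them to all of these loops gives a standard $2$-handle. Every Casson handle contains each Casson handle obtained by adding branches to its tree.
\item[(C2)] A Casson handle is homeomorphic to an open $2$-handle, relative to the attaching region. There is a constant $h$ such that every Casson tower of height $h$ contains a Casson handle with the same framed attaching circle \cite{Fre82}.
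\item[(C3)] Attach towers with only positive double points to $B^4$ along a Legendrian link. Suppose each framing is at most $tb-1+2k$, where $k\geq1$ is the number of double points in the first stage of the corresponding tower. Then the result is a Stein domain, and its standard Kirby diagram can be made Legendrian with all framings $tb-1$ \cite[proof of Theorem 3.1]{Gom98}.
\end{enumerate}

\subsection{Exhaustions of slice $\R^4$'s}
Let $X=B^4\setminus\nu(D)$, so that $\partial X=S^3_0(K)$, and let $T_n\subset H$ be the tower of height $n$. A \emph{stage of height $n$} of $\cR(D,H)$ is a copy of $X\cup T_n$, shrunk into the interior by deleting a collar of its boundary. We take all collars to agree with a fixed collar of $\partial X$ near a point away from the attaching circle. The collar line $\gamma$ through this point then meets the boundary of each stage transversely once. Stages exhaust $\cR(D,H)$, and $\cR(D,H)$ embeds in $X\cup(2\text{-handle})=B^4$.

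\begin{lemma}\label{lem:stage}
Let $A\subset\inte A'$ be stages, with $A'$ of greater height than $A$.
\begin{enumerate}
\item The group $\pi_1(\partial A)$ surjects onto a free group of rank $b_1(\partial A)$.
\item The map $\pi_1(\partial A)\to\pi_1(A'\setminus\inte A)$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ have height $n\geq1$; the case $n=0$ is the same, with the meridian in place of the double point loops. The manifold $\partial A$ is obtained from $\partial T_n=\#^kS^1\times S^2$ by replacing the attaching solid torus with the exterior $E_K$ of $K$. The degree one map from $E_K$ to a solid torus gives a map $\partial A\to\#^kS^1\times S^2$ that is onto on $\pi_1$ and an isomorphism on $H_1$. This proves (1).

Attaching $2$-handles to the top double point loops gives a cobordism from $\partial A$ to $S^3$. Upside down it is built from $S^3$ with $2$-handles, so it is simply connected. Hence these loops normally generate $\pi_1(\partial A)$. They bound immersed disks in the next stage, which proves (2).
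\end{proof}

The next lemma is a version of the nested families in \cite{Fre82,DF92}. Order the Cantor set $\{0,1\}^{\mathbb N}$ lexicographically.

\begin{lemma}\label{lem:cantor}
For each Casson handle $H$ there are Casson handles $H_t$, $t\in\{0,1\}^{\mathbb N}$, with the following property. For every $D$ there are stages $A_0\subset A^*$ of $\cR(D,H)$, with $A_0$ of height zero, and embeddings of the manifolds $\cR_t=\cR(D,H_t)$ in $\inte A^*$, such that:
\begin{enumerate}
\item each $\cR_t$ is exhausted by stages of strictly increasing height, beginning with $A_0$, whose boundaries meet $\gamma$ transversely once;
\item if $s<t$, then $\cR_s$ lies in the interior of one of these stages of $\cR_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a stage of height $n$ of a slice $\R^4$ called $\cR$. Apply (C2) to the towers of height $h$ attached to the top of $T_n$. This gives a slice $\R^4$, denoted $\cR[A]$, that has $A$ as a stage and lies in the interior of a stage of $\cR$ of height $n+h$. The construction depends only on the towers and takes place away from $\gamma$.

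We define a slice $\R^4$ $\cR_\sigma$ and a stage $A_\sigma\subset\cR_\sigma$ for each finite binary word $\sigma$. For the empty word take $\cR(D,H)[A_0]$ and $A_0$, and let $A^*$ be a stage of $\cR(D,H)$ containing $\cR(D,H)[A_0]$ in its interior. Suppose $A_\sigma$ has height $n$. Put $\cR_{\sigma0}=\cR_\sigma[A_\sigma]$, and let $A_{\sigma0}$ be a stage of it of height $n+1$ containing $A_\sigma$ in its interior. Put $\cR_{\sigma1}=\cR_\sigma$, and let $A_{\sigma1}$ be a stage of height $n+h$ containing $\cR_{\sigma0}$ in its interior.

Let $\cR_t$ be the union of the $A_\sigma$ over the initial segments $\sigma$ of $t$. Each is included in the next as a stage, so $\cR_t=\cR(D,H_t)$, where $H_t$ is the union of the corresponding towers. Also $\cR_t\subset\cR_\sigma$ for each such $\sigma$. If $s=\sigma0\cdots$ and $t=\sigma1\cdots$, then $\cR_s\subset\cR_{\sigma0}\subset\inte A_{\sigma1}$.
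\end{proof}

\subsection{End-sums and merging ends}\label{sec:merge}
Rays are always properly embedded. Any two rays in the same collared end of a $4$-manifold are ambiently isotopic, both in the smooth category and, for locally flat rays, in the topological category \cite{CG19}. A \emph{cross-section} of a collared end with a smooth ray $\gamma$ is a closed, connected, smooth hypersurface that meets $\gamma$ transversely once and bounds a closed one-ended neighborhood of the end. Cross-sections exist arbitrarily far out, as one sees by thickening a large compact set along an initial segment of $\gamma$.

Let $V'$ be a connected smooth $4$-manifold with distinct ends $e_0,\dots,e_r$. Suppose $e_0$ is smoothly a product $Y\times[0,\infty)$, and each other $e_j$ is topologically collared by $S^3$. To \emph{merge} these ends, delete disjoint, smooth, properly embedded lines, the $j$th running from $e_0$ to $e_j$ and agreeing with a product ray near $e_0$. For example, the end-sum $V\natural\cR$ is obtained from $V\#\cR$ by merging.

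Given cobordisms $W_1,W_2$, each with a framed path joining its two ends, write $W_1\bowtie W_2$ for their sum along the paths. It is a cobordism between the connected sums of the ends.

\begin{lemma}\label{lem:merge}
The merged manifold is homeomorphic to the result of filling in each of $e_1,\dots,e_r$ with a point. The merged end has a cofinal sequence of cross-sections $Y\#Z^1_i\#\cdots\#Z^r_i$, where $(Z^j_i)_i$ is a cofinal sequence for $e_j$. The cobordisms between them are the sums $(Y\times I)\bowtie W^1_i\bowtie\dots\bowtie W^r_i$ of the cobordisms in the separate ends.
\end{lemma}

\begin{proof}
After a topological isotopy, the $j$th line is radial in the collar of $e_j$. Together with the added point it is then a locally flat ray, and deleting such a ray does not change the homeomorphism type. For the second statement, choose cross-sections of the separate ends meeting the lines once, and join them by the boundaries of thinner and thinner tubular neighborhoods of the lines.
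\end{proof}

\section{Instanton Floer preliminaries}\label{sec:prelim}

We use framed instanton homology with complex coefficients \cite{KM11a,KM11b,Sca15}. Let $Y$ be a closed, connected, oriented $3$-manifold with a framed basepoint. Let $w$ be a Hermitian line bundle on $Y$, which we identify with a dual multicurve and omit when it is trivial. Give $Y^\#=Y\#T^3$ the $U(2)$-bundle whose determinant is $w$ on $Y$ and has odd degree on a fixed torus $T^2\subset T^3$.

The group $\Is(Y,w)$ is the Morse homology of a perturbed Chern--Simons functional $\CS+f$ for this bundle. The gauge group is the determinant-one group, extended by the class in $H^1(Y^\#;\Z/2)$ dual to $T^2$. All critical points are irreducible. For trivial $w$, the flat connections are parametrized by $\Hom(\pi_1Y,SU(2))$.

A cobordism $W$ is connected, and carries a line bundle and a framed path between the basepoints. Counting perturbed instantons of index zero on $W^\#=W\bowtie(T^3\times I)$ gives a map $\Is(W)$, well defined up to sign. These maps respect composition.

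Baldwin and Sivek \cite{BS23} use the determinant-one gauge group and then pass to the $2$-eigenspace of $\mu(\mathrm{pt})$. Each model is one half of the $\Z/8$-graded Floer homology of $Y^\#$, cut out by an involution of degree four that commutes with cobordism maps. So dimensions and ranks agree in the two models. Section \ref{sec:rank} concerns only ranks, and there we use their model.

\begin{enumerate}
\item[(I1)] We have $\Is(S^3)=\C$ and $\dim\Is(S^1\times S^2)=2$. The Euler characteristic of $\Is(Y)$ is $|H_1(Y)|$ when $b_1(Y)=0$ \cite{Sca15}. Up to isomorphism, groups and maps depend only on the bundles modulo $2$. Turning a cobordism upside down gives the adjoint map. If the fundamental group of one end surjects onto $\pi_1(W)$, then $\rank\Is(W)$ does not depend on the framed path, since any two choices differ by a diffeomorphism of that end.
\item[(I2)] There is a K\"unneth isomorphism $\Is(Y_1,w_1)\otimes\Is(Y_2,w_2)\cong\Is(Y_1\#Y_2,w_1+w_2)$, under which $\Is(W_1\bowtie W_2)=\pm\Is(W_1)\otimes\Is(W_2)$. It is induced by Floer's excision cobordism from $Y_1^\#\sqcup Y_2^\#$ to $(Y_1\#Y_2)^\#$, which has $\chi=\sigma=0$. The reverse excision cobordism also induces an isomorphism. See \cite[\S5]{KM11b} and \cite[\S7]{Sca15}.
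\item[(I3)] Let $Y_j$ denote $j$-surgery on a framed knot in $Y\setminus w$, and let $w'$ be the union of $w$ and a meridian of the knot. There is an exact triangle
\[
\Is(Y,w)\to\Is(Y_j,w)\to\Is(Y_{j+1},w')\to\Is(Y,w),
\]
whose maps are induced by the $2$-handle cobordisms with suitable bundles \cite[\S2]{Sca15}.
\item[(I4)] A connected surface $\Sigma\subset Y$ of genus $g\geq1$ defines an operator $\mu(\Sigma)$, depending only on its homology class, whose eigenvalues are even integers in $[2-2g,2g-2]$. Write $\Is(Y,w|\Sigma)$ for its generalized $(2g-2)$-eigenspace. Cobordism maps and the K\"unneth isomorphism intertwine the operators of homologous surfaces. See \cite[\S7]{KM10} and \cite[\S1.2]{BS23}.
\item[(I5)] If the bundle is trivial on $\overline{\CP}{}^2$, then $\Is(W\#\overline{\CP}{}^2)=\pm\Is(W)$. This follows from \cite[Theorem 1.16]{BS23} for $W=S^3\times I$, and then from (I2) in general.
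\end{enumerate}

\begin{lemma}\label{lem:nonzero}
\begin{enumerate}
\item Every closed, connected, oriented $Y$ has a line bundle $w$ with $\Is(Y,w)\neq0$.
\item If $K$ is a nontrivial slice knot, then $\dim\Is(S^3_0(K))\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), by (I1) and (I2) we may assume that $Y$ is irreducible with $b_1>0$. Choose $w$ with odd degree on a connected, nonseparating surface of minimal genus in its class. The unframed group $I(Y)_w$ is nonzero by \cite[Theorem 7.21]{KM10}. By \cite[Theorem 1.3]{Sca15}, the dimension of $\Is(Y,w)$ equals that of the kernel of a nilpotent operator on $I(Y)_w$, so it is positive.

For (2), use the triangle for $S^3$, $S^3_0(K)$ and $S^3_1(K)$. The bundle on the $0$-trace is trivial on $S^3_0(K)$, hence trivial. The trace embeds in $S^4$, so its complement gives a left inverse to the first map. Thus $\dim\Is(S^3_0(K))=1+\dim\Is(S^3_1(K))$. The last dimension is odd. By \cite[Theorem 1.15]{BS23} it equals one only for the unknot and the right-handed trefoil.
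\end{proof}

\section{Levels and the periods of an end}\label{sec:levels}

\subsection{The level of a class}
A \emph{level function} on a finite-dimensional vector space is a function $\ell$ with values in $\R\cup\{-\infty\}$ such that every set $\{\ell\leq r\}$ is a subspace. It takes finitely many values. For a $4$-manifold $W$ and a connection $A$, put
\[
\delta(W)=\tfrac{3}{16}\big(\chi(W)+\sigma(W)\big),\qquad \kappa(A)=\frac1{8\pi^2}\int\big(|F_A^-|^2-|F_A^+|^2\big),
\]
where $F_A$ is the traceless curvature. The number $\delta$ is additive under composition and under $\bowtie$, and $\delta(W^\#)=\delta(W)$. We normalize $\CS$ so that $\kappa$ on a cylinder is the drop in $\CS$.

We use the standard holonomy perturbations $f$ and their basic properties; see \cite{Don02} and \cite[\S3]{KM11a}. Let $|f|$ be the supremum, over all connections, of the absolute value of $f$ plus the $L^\infty$ norm of its gradient. This is finite, and every perturbation can be approximated in this norm by regular ones.

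Let $\alpha$ be a nondegenerate critical point of $\CS+f$. Choose an oriented $4$-manifold $N$ bounding $Y^\#$ over which the adjoint bundle extends; one exists since $\Omega_3(BSO(3))=0$. Attach a cylindrical end, choose a connection $A$ asymptotic to $\alpha$, and set
\[
\lambda(\alpha)=f(\alpha)-\kappa(A)+\tfrac18\ind(A)+\delta(N).
\]
On a closed $4$-manifold, $\kappa-\frac18\ind-\delta=0$ by the index formula, and all three terms are additive under gluing. So $\lambda(\alpha)$ does not depend on the choices. For the same reason, a connection $A$ on $W^\#$ from a critical point $\alpha$ of $\CS+f_0$ to a critical point $\beta$ of $\CS+f_1$ satisfies
\begin{equation}\label{eq:lambda}
\lambda(\alpha)-\lambda(\beta)+\delta(W)=\kappa(A)+f_0(\alpha)-f_1(\beta)-\tfrac18\ind(A).
\end{equation}
Taking $W$ to be a cylinder shows that
\begin{equation}\label{eq:congruence}
\lambda(\alpha)\equiv(\CS+f)(\alpha)+c\pmod{\tfrac18\Z},
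\end{equation}
with $c$ independent of $f$ and $\alpha$.

Now let $A$ be a perturbed instanton of index zero, and write $E(A)$ for either side of \eqref{eq:lambda}. The perturbations are cut off in collars inside the compact manifold $W^\#$. Let $\eta\leq1$ bound $|f_0|$, $|f_1|$ and the size of the auxiliary perturbation on those collars, which can be taken as small as we like. Then $|F_A^+|\leq C\eta$ pointwise. On the cylindrical ends, $A$ is a downward gradient flow line of $\CS+f_i$. Therefore
\begin{equation}\label{eq:energy}
E(A)\ \geq\ \frac1{8\pi^2}\int_{W^\#}|F_A|^2+f_0(A|_{Y_0^\#})-f_1(A|_{Y_1^\#})-C\eta^2 .
\end{equation}
Here and below, $C$ denotes constants independent of the perturbations. In particular,
\begin{equation}\label{eq:drop}
\lambda(\beta)\leq\lambda(\alpha)+\delta(W)+C\eta .
\end{equation}

For a chain $z$, let $\lambda(z)$ be the maximum of $\lambda$ over the generators appearing in $z$. For $x\in\Is(Y,w)$, let $\ell_f(x)$ be the minimum of $\lambda(z)$ over the cycles representing $x$. This is a level function, finite on nonzero classes. Applying \eqref{eq:drop} to continuation maps gives $|\ell_f-\ell_{f'}|\leq C(|f|+|f'|)$ on nonzero classes. So the limit $\ell=\lim_{|f|\to0}\ell_f$ exists, and
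\begin{equation}\label{eq:approx}
|\ell_f(x)-\ell(x)|\leq C|f|\qquad\text{for all }x\neq0.
\end{equation}
We call $\ell(x)$ the \emph{level} of $x$.

\begin{lemma}\label{lem:level}
The level function $\ell$ is finite on nonzero classes and independent of the metric. Moreover:
\begin{enumerate}
\item $\ell(\Is(W)x)\leq\ell(x)+\delta(W)$ for every cobordism $W$;
\item $\ell(x\otimes y)=\ell(x)+\ell(y)$ under the K\"unneth isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Finiteness follows from \eqref{eq:approx}, and (1) from \eqref{eq:drop}. Applying (1) to a cylinder in both directions gives independence of the metric.

The definitions and (1) apply equally to $Y_1^\#\sqcup Y_2^\#$. Its complex is the tensor product, and $\lambda$ is additive. Clearly $\ell_f(x\otimes y)\leq\ell_f(x)+\ell_f(y)$ there. For the converse, a cycle representing $x\neq 0$ is not the sum of a boundary and a chain with $\lambda<\ell_f(x)$. So some cocycle is nonzero on $x$ and vanishes on all generators with $\lambda<\ell_f(x)$. Tensor it with the corresponding cocycle for $y$. The result is nonzero on $x\otimes y$ and vanishes on all generators with $\lambda<\ell_f(x)+\ell_f(y)$. Hence levels add on the disjoint union.

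Both excision cobordisms have $\delta=0$, so neither isomorphism in (I2) raises levels. Their composite is an automorphism that carries each finite-dimensional space $\{\ell\leq r\}$ into itself, and hence onto itself. So both isomorphisms preserve levels.
\end{proof}

\subsection{Cobordisms that kill the fundamental group}
If a cobordism kills the fundamental group of its incoming end, then instantons of small energy are nearly trivial on that end. We show that they can account for at most one dimension of Floer homology.

\begin{proposition}\label{prop:strict}
Let $W$ be a cobordism from $Z$ to $Z'$ with the trivial bundle. Suppose that $\pi_1(Z)$ surjects onto a free group of rank $b_1(Z)$, and that $\pi_1(Z)\to\pi_1(W)$ is trivial. Then every two-dimensional subspace $\Pi\subset\Is(Z)$ contains a nonzero $x$ with
\[
\ell(\Is(W)x)<\ell(x)+\delta(W).
\]
\end{proposition}

\begin{proof}
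\emph{Step 1: the perturbation.} Let $\theta$ be the flat connection on $Z^\#$ given by the trivial representation, and let $k=b_1(Z)$. The kernel of the Hessian of $\CS$ at $\theta$ is $H^1(Z^\#;\operatorname{ad}\theta)\cong H^1(Z;\mathfrak{su}(2))$, by Mayer--Vietoris, and it has dimension $3k$. The representations that factor through the free group form a manifold $SU(2)^k$ of flat connections through $\theta$, of the same dimension. Hence $\CS$ is Morse--Bott near $\theta$.

Choose loops $a_j\subset Z$ representing generators of $\pi_1(Z)$. Let $\psi$ be the holonomy perturbation obtained by averaging $\sum_j(\tr\operatorname{hol}_{a_j}-2)$ over parallel copies of the loops. Then $\psi\leq0$, and $\theta$ is the only flat connection at which $\psi=0$. The restriction of $\psi$ to $SU(2)^k$ has a nondegenerate maximum at $\theta$.

The Lyapunov--Schmidt reduction of $\CS+\epsilon\psi$ at $\theta$ is constant when $\epsilon=0$. Up to a constant, it therefore has the form $\epsilon(\psi|_{SU(2)^k}+O(\epsilon))$, smoothly in $\epsilon$. By the implicit function theorem, there is a closed neighborhood $U$ of $\theta$ such that, for all small $\epsilon>0$, the only critical point of $\CS+\epsilon\psi$ in $U$ is $\theta$, and it is nondegenerate.

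Take $\epsilon_n\to0$. Choose regular perturbations $f_n$ on $Z^\#$ so close to $\epsilon_n\psi$ that $|f_n-\epsilon_n\psi|=o(\epsilon_n)$ and $\CS+f_n$ still has exactly one critical point $\theta_n$ in $U$. Choose regular perturbations $f'_n$ on $(Z')^\#$, and auxiliary perturbations on $W^\#$, of size $o(\epsilon_n)$.

\emph{Step 2: an instanton of small energy.} Suppose that $\ell(\Is(W)x)=\ell(x)+\delta(W)$ for all nonzero $x\in\Pi$. Choose a basis of $\Pi$ whose first vector minimizes $\ell_{f_n}$ among nonzero vectors. Represent both basis vectors by cycles realizing their levels. Every linear combination of these two cycles then realizes the level of its class. Some nontrivial combination $z_n$ does not involve $\theta_n$. Call its class $x_n$. After passing to a subsequence, $\ell(x_n)=r$ is constant, and $\lambda(z_n)\leq r+O(\epsilon_n)$ by \eqref{eq:approx}.

The image of $z_n$ under the chain map represents $\Is(W)x_n$. By \eqref{eq:approx} for $f_n'$, it involves a generator $\beta_n$ with
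\begin{equation}\label{eq:beta}
\lambda(\beta_n)\geq r+\delta(W)-o(\epsilon_n).
\end{equation}
So there is an instanton $A_n$ of index zero from some $\alpha_n\neq\theta_n$ to $\beta_n$, with $\lambda(\alpha_n)\leq r+O(\epsilon_n)$. In particular, $E(A_n)\leq O(\epsilon_n)$.

Apply \eqref{eq:energy} to $W^\#$ with a unit cylinder added at each end. On this larger manifold, $\|F_{A_n}\|_{L^2}\to0$ and $\|F^+_{A_n}\|_{L^\infty}\to0$. By Uhlenbeck's theorem, after gauge transformations a subsequence converges on $W^\#$ to a flat connection, in $L^p_1$ for all $p$ and hence in $C^0$. The limit has trivial holonomy along each $a_j$, because $a_j$ is null-homotopic in $W$. Thus $\psi(A_n|_{Z^\#})\to0$, and so $f_n(A_n|_{Z^\#})=o(\epsilon_n)$. Now \eqref{eq:energy} for $W^\#$ itself gives $E(A_n)\geq-o(\epsilon_n)$. With \eqref{eq:beta} we obtain
\begin{equation}\label{eq:alpha}
r-o(\epsilon_n)\leq\lambda(\alpha_n)\leq r+O(\epsilon_n).
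\end{equation}

\emph{Step 3: the contradiction.} After passing to a subsequence, $\alpha_n$ converges to a flat connection $\alpha$. Since $\alpha_n\notin U$, we have $\alpha\neq\theta$, and so $\psi(\alpha)<0$. The \L ojasiewicz--Simon inequality \cite[Proposition 4.2.1]{MMR94} gives $\vartheta\in(0,\frac12]$ with
\[
|\CS(\alpha_n)-\CS(\alpha)|^{1-\vartheta}\leq C\|F_{\alpha_n}\|_{L^2}=O(\epsilon_n).
\]
Hence $\CS(\alpha_n)=\CS(\alpha)+o(\epsilon_n)$. By \eqref{eq:congruence},
\[
\lambda(\alpha_n)=r_n+\epsilon_n\psi(\alpha)+o(\epsilon_n),
\]
where the $r_n$ lie in a single coset of $\frac18\Z$. By \eqref{eq:alpha}, $r_n\to r$, so $r_n=r$ for large $n$. Since $\psi(\alpha)<0$, this contradicts the lower bound in \eqref{eq:alpha}.
\end{proof}

\subsection{Periods}
Let $e$ be a collared end of a smooth, oriented $4$-manifold. Fix a framed ray $\gamma$ in $e$ and a line bundle $w$ over a neighborhood of $e$. For a cross-section $Z$ in this neighborhood and $x\in\Is(Z,w)$, set
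\[
\ell_e(x)=\inf_{Z'}\big(\ell(\Is(W)x)-\delta(W)\big)\in\R\cup\{-\infty\}.
\]
Here $Z'$ ranges over the cross-sections beyond $Z$, and $W$ is the cobordism between them, with path $\gamma\cap W$. By Lemma \ref{lem:level}, the quantity in parentheses is nonincreasing as $Z'$ moves out. So $\ell_e$ is a level function, and it can be computed along any cofinal sequence.

\begin{definition}
The end $e$ is \emph{live} if $\ell_e$ takes a finite value for some $w$ and $Z$. A \emph{period} of $e$ is a difference of two finite values of $\ell_e$ on the same group $\Is(Z,w)$. For a smooth $4$-manifold $V$, let $\Gamma(V)\subset\R$ be the group generated by the periods of all collared ends of its canonically oriented double cover. (For orientable $V$, this cover is $V\sqcup\overline V$.)
\end{definition}

For example, $\Gamma(\R^4)=0$, since $\Is(S^3)$ is one-dimensional.

\begin{lemma}\label{lem:countable}
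Liveness and the set of periods do not depend on the framed ray. The group $\Gamma(V)$ is a countable diffeomorphism invariant of $V$.
\end{lemma}

\begin{proof}
Any two rays in $e$ are ambiently isotopic, and any two oriented framings of a ray are homotopic. This proves the first statement, and invariance follows.

Pushing classes forward to a later cross-section shifts $\ell_e$ by a constant. So, for fixed $w$, every period arises on a member of a fixed cofinal sequence, and each member contributes finitely many. Near an end collared by $Y$, line bundles are classified by the countable group $H^2(Y;\Z)$. Finally, collared ends are isolated, so there are only countably many of them.
\end{proof}

\begin{lemma}\label{lem:periodsum}
Let $e$ be obtained by merging ends $e_0,\dots,e_r$ of an oriented manifold as in Section \ref{sec:merge}. If $e_1,\dots,e_r$ are live, then every period of $e_r$ is a period of $e$.
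\end{lemma}

\begin{proof}
The product end $e_0$ is live by Lemma \ref{lem:nonzero}(1). By Lemma \ref{lem:merge}, (I2) and Lemma \ref{lem:level}(2),
\[
\ell_e(x_0\otimes\dots\otimes x_r)=\ell_{e_0}(x_0)+\dots+\ell_{e_r}(x_r).
\]
Fix $x_0,\dots,x_{r-1}$ with finite values, and vary $x_r$.
\end{proof}

\section{The cobordism map between $0$-surgeries}\label{sec:rank}

\subsection{A key theorem}
Let $K\subset S^3$ be a knot, let $Z=S^3_0(K)$, and let $m\subset Z$ be a $0$-framed meridian of $K$. Let $W_n$ be the cobordism obtained from $Z\times I$ by attaching the first $n\geq1$ stages of $\CH^+$ along $m$, with the trivial bundle. Its other end is $0$-surgery on the $n$-fold Whitehead double of $K$.

\begin{theorem}\label{thm:rank}
For every knot $K$ and every $n\geq1$,
\[
\rank\Is(W_n)\geq\tfrac12\big(\dim\Is(S^3_0(K))-1\big).
\]
\end{theorem}

The idea is to embed all of $W_n$ in a cobordism made of one special $2$-handle and a sequence of Lefschetz handles. The Lefschetz handles induce isomorphisms, and the rank of the special handle can be estimated from exact triangles.

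\begin{lemma}\label{lem:lefschetz}
Let $\Sigma\subset Y$ be a connected surface of genus $g\geq2$ with $w\cdot\Sigma$ odd, and let $c\subset\Sigma\setminus w$ be a nonseparating curve, framed by $\Sigma$. The $(-1)$-framed $2$-handle along $c$, with a suitable bundle, induces an isomorphism $\Is(Y,w|\Sigma)\to\Is(Y_{-1},w|\Sigma)$.
\end{lemma}

\begin{proof}
In $Y_0$ the class $[\Sigma]$ is represented by a connected surface of genus $g-1\geq1$. So $2g-2$ is not an eigenvalue of $\mu(\Sigma)$ there, by (I4). Now apply (I3).
\end{proof}

For $\Sigma$ closed of genus $g\geq2$, let $P=\Sigma\times S^1$ and $w=\{\mathrm{pt}\}\times S^1$, and put $q=\dim\Is(P,w|\Sigma)$. Then $q>0$. Indeed, the corresponding group is nonzero for $0$-surgery on a fibered knot of genus $g$, with $w$ its meridian \cite[Theorem 1.17]{BS23}. That manifold is related to $P$ by surgeries as in Lemma \ref{lem:lefschetz}, because twists along nonseparating curves generate the mapping class group.

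Let $S$ be a Stein domain given by a Legendrian Kirby diagram, and let $L_1$ be the attaching circle of one of its $2$-handles $h_1$. Given a framed knot $m$ in a $3$-manifold $Z$, let $S_m$ be the cobordism obtained from the boundary sum of $Z\times I$ and $S\setminus h_1$ by attaching a $2$-handle along $m\#L_1$. If $m$ is the $0$-framed unknot in $S^3$, then $S_m$ is $S$ minus a ball.

\begin{lemma}\label{lem:embed}
There are a surface $\Sigma$ of genus at least two and nonseparating curves $c_1,\dots,c_N$ in distinct fibers of $P$, disjoint from $w$, with the following property. Let $\cV$ be obtained from $(Z\#P)\times I$ by attaching $(-1)$-framed $2$-handles along $m\#c_1,c_2,\dots,c_N$, where the $c_i$ are framed by their fibers. Then $\cV$ is the composite of $S_m\bowtie(P\times I)$ and another cobordism.
\end{lemma}

\begin{proof}
We use the Lefschetz fibration on $S$ constructed in \cite{AO01} and \cite[Appendix]{Pla04}. It presents $S$ as $\Sigma_0\times D^2$ with $(-1)$-framed $2$-handles attached along homologically nontrivial curves $c_i$ in distinct pages. The original $2$-handles are among these, and the remaining handles together with $\Sigma_0\times D^2$ form the original $1$-handlebody. Number the curves so that $c_1$ corresponds to $h_1$. Embed $\Sigma_0$ in a closed surface $\Sigma$ of genus at least two with connected complement, so that each $c_i$ is nonseparating in $\Sigma$.

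Identify an arc of $\partial D^2$ containing the relevant pages with an arc $J\subset S^1$, and place $w$ outside $\Sigma_0\times S^1$. Form $Z\#P$ in a ball $B\subset\Sigma_0\times J$ that meets $c_1$ in an arc. Inside $(Z\#P)\times I$, consider
\[
(Z\#P)\times[0,\tfrac14]\ \cup\ (Z\#B)\times[\tfrac14,\tfrac12]\ \cup\ \big(Z\#(\Sigma_0\times J)\big)\times[\tfrac12,1].
\]
Since $\Sigma_0\times J$ is $B$ with $1$-handles attached, this is a boundary sum of $(Z\#P)\times I$ with $\Sigma_0\times D^2$. Its boundary contains the attaching curves, in the same position as in the description of $S_m$. Its union with the $2$-handles is therefore $S_m\bowtie(P\times I)$. After adding a collar to $\cV$, this gives the factorization.
\end{proof}

\begin{corollary}[cf.\ \cite{BS18}]\label{cor:stein}
If $S$ is a Stein domain as above, then $S$ minus a ball, with a suitable bundle, induces a nonzero map $\Is(S^3)\to\Is(\partial S,w')$ for some $w'$.
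\end{corollary}

\begin{proof}
Take $m$ to be the unknot. By Lemma \ref{lem:lefschetz}, $\cV$ induces an isomorphism on the nonzero group $\Is(P,w|\Sigma)$, for a suitable bundle. Restrict this bundle to $S$, and apply Lemma \ref{lem:embed} and (I2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $S$ be $B^4$ with the first $n$ stages of $\CH^+$ attached along a $0$-framed unknot. This is Stein by (C3), since $0=(-1)-1+2$. If $h_1$ is the $2$-handle of the first stage, then $S_m=W_n$. Apply Lemma \ref{lem:embed}, write $c=c_1$, and put $d=\dim\Is(Z)$. The group $\Is(Z\#P,w|\Sigma)$ has dimension $qd$.

Let $G_j$ be the map on this group induced by the $j$-framed $2$-handle along $m\#c$. This knot is nonzero in mod $2$ homology. So the bundle on the handle cobordism is determined modulo $2$ by its restriction to $Z\#P$, and $\rank G_j$ is unambiguous.

\emph{Step 1: $q\cdot\rank\Is(W_n)\geq\rank G_{-1}\geq\rank G_0$.} Attach the handles of $\cV$ in order. The first induces $G_{-1}$. The others induce isomorphisms on the top eigenspaces by Lemma \ref{lem:lefschetz}. Thus, with a suitable bundle, $\cV$ has the same rank as $G_{-1}$ on $\Is(Z\#P,w|\Sigma)$.

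The group $H^2(W_n,Z;\Z/2)\cong\Z/2$ is the image of $H^1(Z;\Z/2)$, so $H^2(W_n;\Z/2)$ injects into $H^2(Z;\Z/2)$. Hence our bundle is trivial modulo $2$ on $W_n$. The first inequality now follows from Lemma \ref{lem:embed} and (I2). The choice of path in $W_n$ is immaterial by (I1), since $W_n$ is built from its outgoing end with $2$- and $3$-handles.

For the second inequality, blow up the $0$-framed handle cobordism and slide the handle over the exceptional sphere. The result begins with the $(-1)$-framed handle cobordism. Now use (I5).

\emph{Step 2: the surgered manifolds.} Let $l_c$ and $m_c$ be the fiber-framed longitude and the meridian of $c$. For slopes $s,s'$ forming a basis of $H_1(\partial E_K)$, let
\[
M(s,s')=E_K\cup(P\setminus\nu(c)),
\]
glued so that $l_c$ goes to $s$ and $m_c$ goes to $s'$. The two orientation-reversing gluings differ by $-1$. They give the same result, because $\Sigma$ has an orientation-preserving diffeomorphism reversing $c$. Changing $s'$ by $\pm s$ amounts to $\pm1$-surgery on a copy of $c$ in a nearby fiber. By Lemma \ref{lem:lefschetz},
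\[
\Delta(s)=\dim\Is(M(s,s'),w|\Sigma)
\]
therefore depends only on $s$.

For fixed $s'$, the manifolds $M(s,s')$ are the integer surgeries on a knot in $E_K(s')\#P$, namely the connected sum of $c$ with the core of the Dehn filling $E_K(s')$. The meridian of this knot is $m_c$. It bounds the punctured torus $c'\times S^1$ in $P\setminus\nu(c)$, where $c'\subset\Sigma$ meets $c$ once. So the extra curve in (I3) does not affect the dimensions.

\emph{Step 3: counting.} First let $s'$ be the meridian of $K$. Then $E_K(s')=S^3$, and (I3) gives $|\Delta(j)-\Delta(j+1)|\leq q$ for all integers $j$. Thus $|\Delta(1)-\Delta(-1)|\leq2q$.

Next let $s'$ be the longitude, so that $E_K(s')=Z$. The framings $-1,0,1$ on $m\#c$ give the slopes $\varepsilon,\infty,-\varepsilon$, for some sign $\varepsilon$. By exactness,
\[
2\rank G_{-1}=qd+\Delta(\varepsilon)-\Delta(\infty),\qquad 2\rank G_0=qd+\Delta(\infty)-\Delta(-\varepsilon).
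\]
Adding these and using Step 1,
\[
2q\cdot\rank\Is(W_n)\geq\rank G_{-1}+\rank G_0\geq qd-q. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:rank}
Let $D$ be a slice disk for a nontrivial knot, and let $H$ have an infinite positive chain. If $A_0\subset\inte A$ are stages of $\cR(D,H)$ with $A_0$ of height zero, then $\Is(A\setminus\inte A_0)$ has rank at least two, for every framed path.
\end{corollary}

\begin{proof}
We may assume that $A$ has height $n\geq1$. By (C1), attaching $2$-handles to the top double point loops not on the chain turns $A\setminus\inte A_0$ into $W_n$. Now apply Theorem \ref{thm:rank}, Lemma \ref{lem:nonzero}(2) and (I1).
\end{proof}

\subsection{Negative double points}

\begin{remark}\label{rem:sharp}
If $H$ has no infinite positive chain, then the rank in Corollary \ref{cor:rank} is at most one for all high enough stages. Indeed, by K\"onig's lemma only finitely many vertices are joined to the root by positive edges. Blow up the negative double points of these self-plumbed handles. This removes those double points without changing any framing. Working down from the top with (C1), we find an ordinary $2$-handle attached to $X$ along $m$. So a blow-up of a high enough stage contains a $4$-ball around $A_0$, and by (I5) the map factors through $\Is(S^3)$.
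\end{remark}

\section{Collared ends}\label{sec:collared}

A collared end need not be a smooth product in any smoothing, as when $V$ is a punctured nonsmoothable closed manifold. In this section we show that it can be made a product at the cost of creating at most two live ends. The section is not needed for Theorem \ref{thm:main} or Corollary \ref{cor:product}.

\begin{lemma}\label{lem:neck}
Let $S$ be a Stein domain, and let $Q\subset\inte S$ be a compact topological $4$-dimensional submanifold bounded by a locally flat $3$-sphere. Then the end $e$ of $S\setminus Q$ facing $Q$ is live.
\end{lemma}

\begin{proof}
Delete a smooth ball from $\inte Q$, and regard the rest of $S$ as a cobordism from $-\partial S$ to $S^3$. By Corollary \ref{cor:stein} and (I1), it induces a nonzero map for a suitable bundle and every path. The bundle is trivial near $e$. Fix a ray in $e$ and a cross-section $Z$ near $e$. Let $W_Z$ be the part of the cobordism beyond $Z$, and put $r=\ell(1)-\delta(W_Z)$, where $1$ generates $\Is(S^3)$.

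Let $Z'$ be a later cross-section, and let $W$ be the cobordism from $Z$ to $Z'$. Extend the segment of the ray in $W$ to a path across the whole cobordism, meeting $Z$ and $Z'$ once each. The resulting map $\Is(W_Z)\colon\Is(Z)\to\Is(S^3)$ is nonzero. By Lemma \ref{lem:level}(1), it vanishes on the subspace
\[
\{x:\ell(\Is(W)x)-\delta(W)<r\}.
\]
So these subspaces are proper. They increase with $Z'$, so their union is proper too. Any $x$ outside the union has $\ell_e(x)\geq r$.
\end{proof}

Call an open manifold $U$ \emph{two-sided} if it is the interior of $B^4$ with Casson handles attached, subject to two conditions. The attaching link is either a split union of $0$-framed Hopf links or a $+1$-framed unlink, and every self-plumbed handle has at least two double points of each sign. By (C1) and (C3), pruning the negative double points embeds any compact subset of $U$ in a Stein domain. The same is true of $\overline U$. So if $Q\subset U$ is as in Lemma \ref{lem:neck}, then the end of $U\setminus Q$ facing $Q$ is live with both orientations.

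\begin{proposition}\label{prop:smoothing}
Let $V$ be a connected topological $4$-manifold with an end collared by $Y\times[0,\infty)$. After deleting at most two points, $V$ has a smoothing that is a product on $Y\times[1,\infty)$ and in which the new ends are live with both orientations.
\end{proposition}

\begin{proof}
Let $M=V\setminus(Y\times(1,\infty))$. If $M$ is noncompact, it is smoothable by Quinn's theorem \cite[\S8.2]{FQ90}, and no points are needed. So assume that $M$ is compact. We use the fact that a compact, connected $4$-manifold with zero Kirby--Siebenmann invariant becomes smoothable after summing with enough copies of $S^2\times S^2$ \cite[\S8.6]{FQ90}.

Suppose first that $\mathrm{ks}(M)=0$, and smooth $M\#k(S^2\times S^2)$, with $k\geq1$. The punctured $\#k(S^2\times S^2)$ summand is a smooth, simply connected, open manifold $\Omega$. By Casson's embedding theorem \cite{Cas86}, $\Omega$ contains a $4$-ball with Casson handles attached along $k$ split $0$-framed Hopf links, carrying $H_2(\Omega)$. By (C1) we may assume that its interior $U$ is two-sided. By (C2), $U$ contains a topological copy $Q$ of $\#k(S^2\times S^2)$ minus an open ball, with locally flat boundary.

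The region between $\partial Q$ and the connected sum sphere is simply connected and has the homology of $S^3\times I$. It is therefore homeomorphic to $S^3\times I$ \cite{Fre82,FQ90}. Deleting $Q$ gives a smoothing of $M$ minus a point, whose new end is live with both orientations.

Now suppose that $\mathrm{ks}(M)=1$. Let $*\CP^2$ be the homotopy $\CP^2$ with $\mathrm{ks}=1$, and let $U'$ be a two-sided manifold on the two-component unlink. By (C2) and Freedman's classification, $U'$ is homeomorphic to a punctured $\CP^2\#\CP^2\cong *\CP^2\#*\CP^2$. So it contains a copy $Q'$ of $*\CP^2$ minus an open ball, with an external collar.

Identify the union of $Q'$ and this collar with the corresponding subset of $M\#*\CP^2$. Inside it, choose a compact smooth submanifold $N$ of $U'$, with connected boundary, containing $Q'$ in its interior. The complement of $\inte N$ in $M\#*\CP^2$ is compact and connected, and it has $\mathrm{ks}=0$ by additivity. Apply the first case to this complement and glue $N$ back in. Then delete $Q'$. This gives a smoothing of $M$ minus two points, and both new ends are live with both orientations.
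\end{proof}

\section{Proofs of Theorem \ref{thm:main}, Theorem \ref{thm:collared}, and their corollaries}\label{sec:proofs}

\begin{proposition}\label{prop:family}
Let $D$ be a slice disk for a nontrivial knot, let $H$ have an infinite positive chain, and let $\cR_t$ be as in Lemma \ref{lem:cantor}. The end of each $\cR_t$ is live with both orientations. Moreover, there is a strictly decreasing real function $p$ on the Cantor set such that $p(t)$ is a sum of two periods of the end of $\cR_t$.
\end{proposition}

\begin{proof}
All bundles are trivial, and all paths follow $\gamma$. Let $A$ be a stage in one of the exhaustions of Lemma \ref{lem:cantor}, or $A=A^*$. For $x\in\Is(\partial A_0)$, put
\[
\ell_A(x)=\ell\big(\Is(A\setminus\inte A_0)x\big)-\delta(A\setminus\inte A_0).
\]
By Lemma \ref{lem:level}, $\ell_A\geq\ell_{A'}$ whenever $A\subset\inte A'$. The limiting level function of the end of $\cR_t$ is $\ell_t=\inf_A\ell_A$, taken over its exhaustion.

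Let $A_0^\circ$ be $A_0$ minus a ball, and let $u=\Is(A_0^\circ)(1)$. Each $A$ lies in $B^4$, and $B^4$ minus a ball induces an isomorphism on $\Is(S^3)$ and has $\delta=0$. Apply Lemma \ref{lem:level}(1) on both sides of $\partial A$. This gives $\ell_A(u)=c$, where $c=\ell(1)+\delta(A_0^\circ)$ does not depend on $A$. So $\ell_t(u)=c$ for all $t$, and the end is live. The same argument works with the opposite orientation.

By Corollary \ref{cor:rank}, there is a two-dimensional subspace $\Pi\subset\Is(\partial A_0)$ that injects into $\Is(\partial A^*)$. Then $\ell_t\geq\ell_{A^*}>-\infty$ on $\Pi\setminus\{0\}$. Let $a_t$ and $b_t$ be the maximum and the minimum of $\ell_t$ on $\Pi\setminus\{0\}$, and set
\[
p(t)=(a_t-c)+(b_t-c).
\]
This is a sum of two periods.

Let $s<t$. Choose stages $A\subset\inte A'$ in the exhaustion of $\cR_t$ with $\cR_s\subset\inte A$. Then
\[
\ell_s\geq\ell_A\geq\ell_{A'}\geq\ell_t .
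\]
The space $\Pi$ injects into $\Is(\partial A)$. By Lemma \ref{lem:stage} and Proposition \ref{prop:strict}, there is a nonzero $x\in\Pi$ with $\ell_A(x)>\ell_{A'}(x)$. Hence $\Pi\cap\{\ell_s\leq r\}\subset\Pi\cap\{\ell_t\leq r\}$ for all $r$, with strict inclusion for some $r$. Since $b_t$ and $a_t$ are the values of $r$ at which the dimension of $\Pi\cap\{\ell_t\leq r\}$ reaches one and two, we get $a_s\geq a_t$ and $b_s\geq b_t$, with at least one inequality strict. Thus $p(s)>p(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Reversing orientation mirrors $D$ and changes all signs in $H$. So we may assume that $H$ has an infinite positive chain. All the manifolds in the statement are homeomorphic to $\R^4$ by (C2).

Suppose that $\cR(D,H)$ or some $\cR_t$ were standard. Then $A_0$ would lie in the interior of a smooth $4$-ball, which would lie in the interior of a stage $A$ of $\cR(D,H)$. Choose a path in $A\setminus\inte A_0$ that crosses the boundary of the ball once. The induced map factors through $\Is(S^3)=\C$, contradicting Corollary \ref{cor:rank}. This proves \eqref{it:main1} and shows that each $\cR_t$ is exotic.

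If $\cR_t$ is diffeomorphic to a given manifold $\cR$, with either orientation, then $p(t)\in\Gamma(\cR)$. This group is countable by Lemma \ref{lem:countable}, and $p$ is injective. So there are only countably many such $t$, which proves \eqref{it:main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The Cantor set cannot be covered by fewer than continuum many countable sets, so Theorem \ref{thm:main}\eqref{it:main2} gives continuum many types. There are at most that many smooth $4$-manifolds, since each is determined by a countable triangulation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collared}]
Fix a family $\cR_t$ as in Proposition \ref{prop:family}. Let $V'$ be the smoothing of $V$ minus at most two points given by Proposition \ref{prop:smoothing}. In $V'\#\cR_t$, merge the product end $Y\times[1,\infty)$ with the ends at the deleted points and with the end of $\cR_t$. Call the result $V_t$. By Lemma \ref{lem:merge}, $V_t$ is homeomorphic to $V$.

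Consider the oriented double cover of $V_t$. If $Y$ is orientable, the merged end has two lifts, with opposite orientations. One of them is formed using the end of $\cR_t$ with its given orientation. If $Y$ is not orientable, there is a single lift. It is formed by merging a product end on the oriented double cover of $Y$ with two oppositely oriented copies of each of the other ends.

In either case, all the ends being merged are live, by Propositions \ref{prop:smoothing} and \ref{prop:family}. Lemma \ref{lem:periodsum} then gives $p(t)\in\Gamma(V_t)$. As before, each diffeomorphism type occurs for at most countably many $t$, so there are exactly continuum many types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
In the previous proof, take $V'=Y\times\R$ with its standard smoothing, so that $V_t=(Y\times\R)\natural\cR_t$. The standard embedding of $\cR(D,H_t)$ in $\inte B^4$ is proper on a neighborhood of the collar ray. Hence $V_t$ embeds in $(Y\times\R)\natural\R^4\cong Y\times\R$.
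\end{proof}

\end{document}
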